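\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\na}{\nabla}\newcommand{\p}{\partial}\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}\newcommand{\fy}{\varphi}\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}\newcommand{\Om}{\Omega}\newcommand{\s}{\sigma}
\newcommand{\I}{\infty}\newcommand{\les}{\lesssim}
\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}\newcommand{\cQ}{\mathcal Q}\newcommand{\cJ}{\mathcal J}
\newcommand{\m}{\mathbf m}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
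\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[4D Zakharov system beyond the ground state]{Scattering beyond the ground state energy and blow-up for the Zakharov system in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zakharov system is studied in the energy space in four dimensions. Global existence and scattering are proved up to and slightly beyond the energy of the ground state, with no symmetry assumption, if the wave data are smaller in $L^2$ than those of the ground state. This characterizes the scattering solutions at and below that energy. For larger wave data we prove blow-up or grow-up below the ground state energy, again without symmetry, and finite time blow-up of radial solutions at or below it.
\end{abstract}

\maketitle

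\section{Introduction and Main Results}

We study the Zakharov system
\begin{equation*}
 i\dot u-\De u=nu,\qquad \ddot n/\alpha^2-\De n=-\De|u|^2
\end{equation*}
for $u:\R^{1+4}\to\C$ and $n:\R^{1+4}\to\R$, which was introduced in \cite{Zak} to describe Langmuir waves. Its formal limit for large sound speed $\alpha$ is the focusing cubic Schr\"odinger equation, for which four is the energy-critical dimension. A rescaling that preserves the energy reduces matters to $\alpha=1$. With $D:=\sqrt{-\De}$ and $N:=n-iD^{-1}\dot n$ the system becomes
\begin{equation}\label{Z}
 (i\p_t-\De)u=nu,\qquad (i\p_t+D)N=D|u|^2,\qquad n=\re N.
\end{equation}
The flow preserves $\|u\|_2$ and the energy
\[
 E_Z(u,N):=\int_{\R^4}|\na u|^2+\tfrac12|N|^2-n|u|^2\,dx,
\]
so we take data $(u_0,N_0)$ in the energy space $H^1\times L^2$. A solution \emph{scatters} if it is global and $(e^{it\De}u(t),e^{-itD}N(t))$ converges in $H^1\times L^2$ as $t\to\pm\I$.

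The ground state $W(x):=(1+|x|^2/8)^{-1}$ solves $-\De W=W^3$ and gives the static solution $(W,W^2)$. Put
\[
 S:=\|W^2\|_2=\|\na W\|_2,\qquad\text{so that}\qquad E_Z(W,W^2)=S^2/2.
\]
The sharp Sobolev inequality is $S\|f\|_4^2\le\|\na f\|_2^2$. Equality holds only for multiples of $W_{\s,y}:=\s^{-1}W((\cdot-y)/\s)$, and these functions are not in $L^2$.

Bejenaru, Guo, Herr and Nakanishi \cite{BGHN} proved global well-posedness and scattering for data that are small in $H^{1/2}\times L^2$, in a range of spaces $H^s\times H^l$ which contains the energy space; see also \cite{KaTs}. Candy, Herr and Nakanishi \cite{CHN1} found the sharp range of $(s,l)$ for analytic well-posedness, and required only $u_0$ to be small, depending on $N_0$. The large data theory has been developed in the potential well
\begin{equation}\label{well}
 E_Z(u_0,N_0)<S^2/2,\qquad \|N_0\|_2<S,
\end{equation}
in analogy with the results \cite{KM,Dod} for the Schr\"odinger equation. Under \eqref{well}, Guo and Nakanishi \cite{GN2} proved scattering for radial data, and global existence without symmetry was obtained in \cite{CHN2}. Candy \cite{C} reduced non-radial scattering to a rigidity statement, which was recently proved by Candy and Nakanishi \cite{CN}. Thus all solutions satisfying \eqref{well} scatter.

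If $E_Z<S^2/2$ and $\|N_0\|_2>S$, radial solutions are known to blow up in finite or infinite time \cite{GN2}, and blow-up in this region is raised as an open question in \cite{CN}. Particular blow-up solutions were constructed by Krieger and Schmid \cite{KS}. In dimensions two and three, Liu \cite{Liu} has just proved finite time blow-up of radial solutions with negative energy, improving on Merle \cite{Merle}. Radial dynamics slightly above the ground state in three dimensions is studied in \cite{GN3}.

Our first main result extends the scattering region across the ground state energy.

\begin{thm}\label{thm1}
For all $M>0$ and $0<B<S$ there is $\e=\e(M,B)>0$ with the following property. If $(u_0,N_0)\in H^1\times L^2$ satisfies
\[
 \|u_0\|_2\le M,\qquad \|N_0\|_2\le B,\qquad E_Z(u_0,N_0)\le S^2/2+\e,
\]
then the solution of \eqref{Z} is global, $u\in L^2(\R;W^{1/2,4})$, and $(u,N)$ scatters.
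\end{thm}

\begin{cor}\label{cor}
Let $(u_0,N_0)\in H^1\times L^2$ and $E_Z(u_0,N_0)\le S^2/2$. Then the solution scatters if and only if $\|N_0\|_2\le S$.
\end{cor}

In particular, the non-scattering threshold solution $W^-$ of Duyckaerts and Merle \cite{DM} has no analogue in $H^1\times L^2$. Our second result describes the other side of the well. We state it for positive times; the same holds for negative times.

\begin{thm}\label{thm2}
Let $(u_0,N_0)\in H^1\times L^2$ with $\|N_0\|_2>S$, and let $T_+$ be the forward lifespan of the solution.
\begin{enumerate}
\item If $E_Z(u_0,N_0)<S^2/2$, then $T_+<\I$ or $\sup_{t\ge0}\|(u,N)(t)\|_{H^1\times L^2}=\I$.
\item If $E_Z(u_0,N_0)\le S^2/2$ and $(u_0,N_0)$ is radial, then $T_+<\I$.
\end{enumerate}
\end{thm}

So the dichotomy of \cite{GN2} holds without symmetry, and for radial data it holds in the strong form and at the threshold. We do not prove finite time blow-up for non-radial data. For non-radial data with $E_Z=S^2/2$ and $\|N_0\|_2>S$ we show only that scattering fails. The number $\e(M,B)$ is not explicit, and $u_0\in L^2$ is used throughout.

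The difficulty in Theorem \ref{thm1} is that the energy no longer keeps $\|N(t)\|_2$ away from $S$, where the uniform estimates of \cite{CHN2,C} degenerate. This can happen near any of the states $(0,N)$ with $\|N\|_2=S$, and near $(zW_{\s,y},W_{\s,y}^2)$ with $|z|\le1$. Since $W\notin L^2$, the mass of $u$ then lies almost entirely at very low frequencies. We show that this property persists backward in time until $\|N\|_2$ is at a fixed distance from $S$, and then it contradicts a theorem of \cite{C}. Near the states of the first kind we combine the normal form of \cite{GN1,BGHN} with the bilinear restriction estimate of \cite{CHN2}, on time intervals that depend on the frequency. Near those of the second kind we use a virial and modulation argument in the manner of \cite{DM}.

It then remains to prove scattering when $\sup_t\|N(t)\|_2<S$. Here we use two ideas of Candy and Nakanishi \cite{CN}: subsonic motion is excluded by a virial inequality, and supersonic motion is excluded because a positive source would radiate. They treat precompact solutions. We apply these ideas to a general bounded solution through tangent measures of its conservation laws (compare \cite{DR}), and conclude as in \cite{Tao,DMu}. This avoids the induction on energy, and gives another proof of the theorem of \cite{CN}.

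The same tangent measures are used for Theorem \ref{thm2}(1). There the solution may concentrate at high frequencies with almost no mass. We show that such concentrations move with bounded speed, and use the virial identity only in the directions transverse to the motion, a device that goes back to Martel \cite{Mar}. For Theorem \ref{thm2}(2) we localize the virial functional of \cite{Merle,GNW,GN2} as in \cite{OT}, and let the radius shrink to zero in finite time.

Section 2 collects known results and basic identities. Section 3 proves scattering under a bound on $\|N\|_2$. Sections 4 and 5 treat the two degenerate regimes, and Section 6 proves Theorem \ref{thm1} and Corollary \ref{cor}. The two parts of Theorem \ref{thm2} are proved in Sections 7 and 8.

\section{Known results and basic identities}

\subsection{Notation and known results}
We write $(f|g)=\int f\bar g\,dx$, and $B_r(x)$ for balls. Let $\dot P_\mu$, $\mu\in2^\Z$, be Littlewood--Paley projections with radial symbols supported in $\mu/2\le|\xi|\le2\mu$. Put $P_1=\dot P_{\le1}$, and $P_\la=\dot P_\la$ for $\la\ge2$. We use the Strichartz estimates \cite{KT} and the dispersive estimate
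\begin{equation}\label{disp}
 \|e^{itD}\dot P_\mu f\|_\I\les\mu^4(1+\mu|t|)^{-3/2}\|f\|_1 .
\end{equation}
For a time interval $J$, let
\[
 \|w\|_{Z(J)}:=\|w\|_{L^\I(J;L^2)}+\|(i\p_t-\De)w\|_{L^2(J;L^{4/3})}.
\]
This norm controls $\|w\|_{L^2(J;L^4)}$. We also put
\[
 \|f\|_Y:=\sup_{\la\ge1}\la^{-4}\|P_\la f\|_\I\les\min(\|f\|_\I,\|f\|_{H^{-2}},\|f\|_{\dot H^{1/2}}).
\]

A \emph{solution} on $I$ is a pair $(u,N)\in C(I;H^1\times L^2)$ solving \eqref{Z} with $u\in L^2_{loc}(I;W^{1/2,4})$. The symmetry $(u,N)(t)\mapsto(\bar u,\bar N)(-t)$ lets us argue in one time direction. The following results are stated in the literature for the unknowns $(\bar u,-N)$.

\smallskip\noindent
\textbf{(A)} \cite{CHN1} All data in $H^1\times L^2$ have a unique maximal solution, which conserves mass and energy. On compact subintervals it is a limit in $C_t(H^1\times L^2)$ of solutions with values in $H^\I\times H^\I$. A global solution with $u\in L^2(\R;W^{1/2,4})$ scatters.

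\smallskip\noindent
\textbf{(B)} \cite[Theorem 1.2]{CHN2} If $\|u_0\|_{H^1}\le A$ and $\|N_0\|_2\le B<S$, then the lifespan is bounded below in terms of $A$ and $B$.

\smallskip\noindent
\textbf{(C)} \cite[Theorem 1.7]{C} For $A>0$ and $0<B<S$ there is $\e_1>0$ such that, if
\[
 \|u_0\|_{H^1}\le A,\qquad\|N_0\|_2\le B,\qquad\sup_{t\ge0}\|e^{-it\De}u_0\|_Y\le\e_1,
\]
then the solution exists on $[0,\I)$, $u\in L^2((0,\I);W^{1/2,4})$, and $\|N(t)\|_2\le(B+S)/2$ for $t\ge0$.

\smallskip\noindent
\textbf{(D)} \cite{CHN2} For $5/3<r\le2$ and $\mu\in2^\Z$,
\[
 \|\dot P_\mu(w\overline{w'})\|_{L^1(J;L^r)}\les\mu^{2-4/r}\|w\|_{Z(J)}\|w'\|_{Z(J)}.
\]

\subsection{Local conservation laws}
Put $\phi:=-D^{-1}\im N\in\dot H^1$ and
\begin{gather*}
 \rho:=|u|^2,\quad j:=\im(u\na\bar u),\quad v:=\na\phi,\quad p:=j+nv,\quad G:=n^2-|v|^2-n\rho,\\
 \Sigma:=2\re(\na\bar u\otimes\na u)+v\otimes v+\tfrac12(G-n\rho)\,\mathrm{Id}.
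\end{gather*}
Then $\|N\|_2^2=\|n\|_2^2+\|v\|_2^2$, $\dot n=-\na\cdot v$ and $\dot\phi=\rho-n$. Direct computation gives
\begin{equation}\label{laws}
 \p_t\rho+2\na\cdot j=0,\qquad \p_tp+\na\cdot\Sigma=\tfrac12\na\De\rho,\qquad \p_t(n\phi)+\na\cdot(\phi v)=-G.
\end{equation}
By (A), these hold in the sense of distributions for all solutions. The first law implies
\begin{equation}\label{mass}
 \Big|\frac d{dt}\int\chi\rho\,dx\Big|\le2\|\na\chi\|_\I\|j\|_1 .
\end{equation}
Hence, for a solution bounded in $H^1\times L^2$,
\begin{equation}\label{speed}
 \int_{B_R(y)}\rho(t)\ge\delta\quad\Longrightarrow\quad\int_{B_{R+C|t-s|/\delta}(y)}\rho(s)\ge\delta/2 .
\end{equation}
We also use
\begin{align*}
 h&:=\int|\na u|^2-n\rho\,dx=E_Z-\tfrac12\|N\|_2^2\ge(1-\|n\|_2/S)\|\na u\|_2^2,\\
 q_Z&:=\tr\Sigma-\tfrac32G=2|\na u|^2-\tfrac52n\rho+\tfrac12(n^2+|v|^2),\\
 K&:=\int q_Z\,dx=\tfrac52E_Z-\tfrac12\|\na u\|_2^2-\tfrac34\|N\|_2^2=2h+\tfrac12(n|n-\rho)+\tfrac12\|v\|_2^2 .
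\end{align*}

Fix a smooth nonincreasing function $\chi_*$ which equals $1$ on $(-\I,0]$ and $0$ on $[1,\I)$. For $R>0$ and $0<\vartheta\le1$, let $\chi_R(x):=\chi_*(\vartheta\log(|x|/R))$ and
\[
 \cV_R:=\int\chi_R\,(x\cdot p+\tfrac32n\phi)\,dx .
\]
By Hardy's inequality,
\begin{equation}\label{Vbd}
 R^{-1}|\cV_R|+|\p_R\cV_R|\les_\vartheta\|j\|_1+\|n\|_2\|v\|_2 .
\end{equation}
By \eqref{laws},
\begin{equation}\label{Vdot}
 \dot\cV_R=\int\chi_Rq_Z\,dx+\int\Big(x\cdot\Sigma\na\chi_R-\tfrac12\rho\,\De\na\cdot(x\chi_R)+\tfrac32\phi\,v\cdot\na\chi_R\Big)dx .
\end{equation}
The last integrand vanishes for $|x|\le R$. It is bounded by
\[
 C\vartheta\big(|\na u|^2+n^2+|v|^2+|n|\rho+(\rho+\phi^2)/|x|^2\big)
\]
with an absolute constant $C$.

\subsection{Variational estimates}
The first lemma is a variant of \cite[Lemma 2.2]{CN} which allows some excess energy.

\begin{lem}\label{alg}
For $0<B<S$ there are $\e_2,c_0>0$ such that, if $a,w\ge0$, $0\le\nu\le B$, $b\le\nu a/S$ and $a-b+\frac12(\nu^2+w^2)\le S^2/2+2\e_2$, then
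\[
 F:=2a-\tfrac52b+\tfrac12(\nu-w)^2\ge c_0a .
\]
\end{lem}
\begin{proof}
We may assume $S=1$ and $b=\nu a$. If $\nu\le3/4$, then $F\ge a/8$. If $3/4\le\nu\le B$, the admissible $(a,\nu,w)$ form a compact set, so it suffices to show $F>0$ when $\e_2=0$. Then $w^2\le1-\nu^2<\nu^2$, which settles the case $\nu\le4/5$. For $\nu>4/5$ we insert $2a\le(1-\nu^2-w^2)/(1-\nu)$ and get
\[
 2F\ge(1-\nu)(2+\tfrac32\nu)-2\nu w+\frac{\frac32\nu-1}{1-\nu}\,w^2 .
\]
This is positive, because $(2+\frac32\nu)(\frac32\nu-1)-\nu^2=\frac14(5\nu-4)(\nu+2)>0$.
\end{proof}

\begin{lem}\label{outer}
Let $u\in H^1\setminus\{0\}$ and $E_Z(u,N)\le S^2/2$. Then $\|N\|_2\ne S$. If $\|N\|_2>S$, then $\int n\rho\,dx>\|\na u\|_2^2>S^2$.
\end{lem}
\begin{proof}
If $\|n\|_2\le S$, then $h>0$, since $u$ is not a Sobolev extremizer, and so $\|N\|_2<S$. If $\|n\|_2>S$, then
\[
 (\|n\|_2/S-1)\|\na u\|_2^2\ge-h\ge\tfrac12(\|n\|_2^2-S^2)>0 . \qedhere
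\]
\end{proof}

In particular, if $E_Z\le S^2/2$, the condition $\|N\|_2>S$ is preserved by the flow.

\section{Scattering under a bound on the wave component}

\subsection{Large scale limits}\label{ss:lim}
Let $(u,N)$ be a solution on $[0,\I)$ that is bounded in $H^1\times L^2$. Let $x_k\in\R^4$, and let either $t_k=0$ or $t_k/k\to\I$. For a density $f$ with
\[
 |f|\les f_0:=\rho+\rho^2+|\na u|^2+n^2+|v|^2,
\]
put $f^k(t,x):=k^4f(t_k+kt,x_k+kx)$. Along a subsequence, each of the finitely many densities used below converges vaguely to a Radon measure $[f]$. It lives on $\{t>0\}$ in the first case and on $\R^{1+4}$ in the second. Let $\m:=[f_0]$. Then $\m(J\times\R^4)\les|J|$ for intervals $J$, and $[f]=\av f\m$ with a bounded function $\av f$. Put
\[
 \cA:=\{X\in\R^{1+4}:\limsup_{r\to0}r^{-1}\m(B_r(X))>0\}.
\]

\begin{lem}\label{tangent}
At $\m$-almost every $X\in\cA$ there is $c\in\R^4$ such that
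\begin{equation}\label{ident}
 2\av j=\av\rho c,\qquad\av\Sigma=\av p\otimes c,\qquad\av G=0 .
\end{equation}
If moreover $\av\rho(X)>0$, then a sequence of the measures $r^{-1}[\rho](X+r\,\cdot)$, $r\to0$, converges vaguely to $\rho_*(dx-ct)\,dt$, for some finite positive measure $\rho_*\ne0$ on $\R^4$.
\end{lem}
\begin{proof}
By \eqref{laws}, $\p_t[\rho]+2\na\cdot[j]=0$ and $\p_t[p]+\na\cdot[\Sigma]=0$. The third law gives $[G]=0$ once we know that $k^{-1}\|\phi(t)\|_{L^2(B_{Ck}(x_k))}\to0$ uniformly in $t$, for each $C$. To see this, take $\mu\sim k^{-1/2}$. The frequencies above $\mu$ contribute $O((k\mu)^{-1})$. For those below $\mu$ we use
\begin{equation}\label{duh}
 N(t)=e^{itD}N_0-i\int_0^te^{i(t-s)D}D\rho(s)\,ds .
\end{equation}
The free part contributes $O(\|\dot P_{\le\mu}N_0\|_2)$, by the inequalities of H\"older and Sobolev. By \eqref{disp}, the integral contributes $O(\mu^3)$ to $\|\dot P_{\le\mu}\phi\|_\I$, hence $O(k\mu^3)$ to our quantity. All three terms tend to zero.

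By the Besicovitch differentiation theorem \cite{AFP}, $\m$-almost every $X$ is a Lebesgue point of all the functions $\av f$. Let $X\in\cA$ be such a point. Along some sequence $r\to0$, the measures $r^{-1}\m(X+r\,\cdot)$ converge to a measure $\m_*\ne0$ with $\m_*(J\times\R^4)\les|J|$. Since $\m(B_r)\les r$, the same rescalings of $[f]$ converge to $\av f(X)\m_*$.

Consider the subspace of those $\zeta\in\R^{1+4}$ for which $\zeta\cdot\na_{t,x}\m_*=0$. By the conservation laws it contains $(\av\rho,2\av j)$ and the four rows of $(\av p,\av\Sigma)$, evaluated at $X$. It contains no nonzero vector with vanishing time component, because $\m_*$ is finite on slabs. Hence it lies in a line $\R(1,c)$, which proves \eqref{ident}. If $\av\rho(X)>0$, then $\m_*$ is invariant along this line, which proves the last claim.
\end{proof}

\subsection{The scattering criterion}

\begin{prop}\label{crit}
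Let $0<B<S$ and let $\e_2$ be as in Lemma \ref{alg}. If a maximal solution satisfies $\sup_t\|N(t)\|_2\le B$ and $E_Z\le S^2/2+\e_2$, then it is global, $u\in L^2(\R;W^{1/2,4})$, and it scatters.
\end{prop}
\begin{proof}
Since $(1-B/S)\|\na u\|_2^2\le h\le E_Z$, the solution is bounded in $H^1\times L^2$. By (B) it is global.

\emph{Step 1: absence of radiation.}
Let $\fy(t):=e^{itD}\fy_0$, where $\hat\fy_0\in C_c^\I(\R^4\setminus\{0\})$ is radial, nonnegative and nonzero. For $\ell\ge1$ and $(\tau,y)\in\R^{1+4}$ put $\psi(t,x):=\fy((t-\tau)/\ell,(x-y)/\ell)$. Let $N_+$ be a weak limit point of $e^{-itD}N(t)$ as $t\to\I$. By \eqref{duh},
\[
 \int_0^\I(\rho|\psi)\,dt=i\,(N_+-N_0\,|\,D^{-1}\psi(0)),
\]
and the integral converges absolutely by \eqref{disp}. As $\tau\to\I$, the function $D^{-1}\psi(0)$ stays bounded in $L^2$ and tends to zero in $L^\I$, uniformly in $y$ and locally uniformly in $\ell$. So we can fix $t_k\ge k^2$ such that
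\begin{equation}\label{norad}
 \Big|\int_0^\I(\rho|\psi)\,dt\Big|\le1/k\qquad(1\le\ell\le k^2,\ \tau\ge t_k/2,\ y\in\R^4).
\end{equation}
We claim that
\begin{equation}\label{evac}
 \frac1k\int_{t_k}^{t_k+k}\|u(t)\|_3^3\,dt\to0 .
\end{equation}
Steps 2--4 prove this by contradiction.

\emph{Step 2: a concentrated part of the mass.}
We have $\|u\|_3^3\les\|u\|_{H^1}^2\sup_y\|u\|_{L^2(B_1(y))}$. So if \eqref{evac} fails, there is $\delta>0$ with the following property, along a subsequence. For all $t$ in a subset of $[t_k,t_k+k]$ of measure at least $\delta k$, there is $y(t)$ with $\int_{B_1(y(t))}\rho(t)\ge\delta$. By \eqref{speed}, each ball $B_{Ck}(y(t))$ carries mass at least $\delta/2$ at time $t_k$. Hence the points $y(t)$ are covered by a bounded number of balls of radius $2Ck$. Let $x_k$ be the center of one that contains such a point for a set of times of measure $\gtrsim k$.

Put $g(t,x):=\rho(t,x)$ if $\int_{B_2(x)}\rho(t)\ge\delta$, and $g(t,x):=0$ otherwise. We take the limits of Section \ref{ss:lim} with these $(t_k,x_k)$. Then $0\ne[g]\le[\rho]$. Moreover $\supp[g]\subset\cA$. Indeed, a point $X\in\supp[g]$ is a limit of rescaled centers of balls of radius $2$ and mass at least $\delta$, so \eqref{speed} gives $[\rho](B_r(X))\gtrsim r$.

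\emph{Step 3: a lower bound.}
We show that, $\m$-almost everywhere,
\begin{equation}\label{lower}
 \av{\,2|\na|u||^2-\tfrac52n\rho+\tfrac12(|n|-|v|)^2\,}\gtrsim\av g .
\end{equation}
It suffices to integrate over boxes $J\times U$ whose boundary is $\m$-null. Take $\chi\in C_c^\I(U)$ with $0\le\chi\le1$ and $\sqrt{1-\chi^2}$ smooth. Put $\chi_k:=\chi((\cdot-x_k)/k)$ and $U_k:=x_k+kU$. At each time let
\[
 a:=\|\na(\chi_k|u|)\|_2^2,\quad b:=\int n\chi_k^2\rho\,dx,\quad\nu:=\|n\|_{L^2(U_k)},\quad w:=\|v\|_{L^2(U_k)} .
\]
Then $a=\int\chi_k^2|\na|u||^2dx+O(1/k)$ and $b\le\nu a/S$. Since $\|n\|_2<S$, we have $\int|\na f|^2-nf^2\,dx\ge0$ for $f=\sqrt{1-\chi_k^2}\,|u|$. Therefore
\[
 a-b+\tfrac12(\nu^2+w^2)\le E_Z+O(1/k),
\]
and Lemma \ref{alg} applies for large $k$. We have $(\nu-w)^2\le\int_{U_k}(|n|-|v|)^2dx$. The set $\{g(t)\ne0\}$ has measure $O(1/\delta)$ by Chebyshev's inequality, so $\int\chi_k^2g\,dx\les\|\chi_ku\|_4^2\les a$. Integrating in time, and letting $k\to\I$ and then $\chi\uparrow1_U$, we get \eqref{lower}.

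\emph{Step 4: the contradiction.}
By Step 2 there is a point $X\in\cA$ with $\av\rho\ge\av g>0$ at which \eqref{lower} and Lemma \ref{tangent} hold. We first show that $|c|\le1$. By \eqref{norad},
\[
 \int\bar\fy\big((X'-X)/r\big)\,d[\rho](X')=0\qquad\text{for all }r>0 .
\]
We can pass to vague limits in such integrals, since the masses of the time slices are bounded, $|\fy|\les(1+|t|)^{-3/2}$, and $\fy\to0$ as $|x|\to\I$. Hence the tangent measure satisfies
\[
 \iint\bar\fy(t,ct+x/r)\,\rho_*(dx)\,dt=0\qquad\text{for all }r>0 .
\]
Letting $r\to\I$ gives $\int\fy(t,ct)\,dt=0$. If $|c|>1$, this integral is a positive multiple of $\int\delta(|\xi|+c\cdot\xi)\hat\fy_0(\xi)\,d\xi>0$. So $|c|\le1$.

For every constant vector $c'$ we have
\[
 |\na u|^2=|\na|u||^2+|j|^2/\rho\ge|\na|u||^2+c'\cdot j-|c'|^2\rho/4 .
\]
We may assume that the corresponding inequalities for $\av\cdot$ hold at $X$. Taking $c'=c$ and using \eqref{ident}, we get $2\av{|\na u|^2}\ge2\av{|\na|u||^2}+c\cdot\av j$. Then \eqref{ident} and $|c|\le1$ give
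\[
 0=\av{q_Z}-c\cdot\av j-c\cdot\av{nv}\ge\av{\,2|\na|u||^2-\tfrac52n\rho+\tfrac12(|n|-|v|)^2\,}.
\]
This contradicts \eqref{lower}, and \eqref{evac} follows.

\emph{Step 5: scattering.}
Fix $T>1$. By \eqref{evac} there are $\tau_k\to\I$ with $\int_{\tau_k-T}^{\tau_k}\|u\|_3\,dt\to0$. For $t\ge\tau_k$,
\[
 e^{-i(t-\tau_k)\De}u(\tau_k)=e^{-it\De}u_0-i\Big(\int_0^{\tau_k-T}+\int_{\tau_k-T}^{\tau_k}\Big)e^{-i(t-s)\De}(nu)(s)\,ds .
\]
The first term tends to zero in $Y$. The first integral is $O(1/T)$ in $L^\I$, since $nu$ is bounded in $L^1$. The second tends to zero in $H^{-2}$, since $\|nu\|_{H^{-2}}\les\|nu\|_{6/5}\le\|n\|_2\|u\|_3$. So (C) applies at time $\tau_k$ if $T$ and then $k$ are large. Negative times are treated in the same way, and (A) gives scattering.
\end{proof}

\section{Normal form and solutions with small gradient}

In the next proposition the wave component may be large.

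\begin{prop}\label{small}
For each $A\ge1$ there is $\eta_0>0$ with the following property. Let $(u,N)$ be a solution on a compact interval $I$ with $\|u\|_2+\|N\|_2\le A$ and $\|\na u\|_2\le\eta\le\eta_0$ on $I$. Then for all $s,t\in I$,
\begin{align}
 \|N(t)-e^{i(t-s)D}N(s)\|_2&\les_A\eta^{1/12},\label{free}\\
 \|u(s)\|_{\dot H^{1/2}}&\les_A\|u(t)\|_{\dot H^{1/2}}^{1/44}.\label{low}
\end{align}
\end{prop}
\begin{proof}
By (A) we may assume that the solution is smooth. Constants may depend on $A$, and space-time norms are taken over $I$ unless indicated. Put
\[
 \|f\|_{(\mu)}:=\|f\|_{L^\I L^2}+\mu^{-5/12}\|f\|_{L^4L^3},\qquad c_\mu(J):=\mu^{-5/12}\|\dot P_\mu N\|_{L^4(J;L^3)} .
\]
For functions with frequency $\sim\mu$, the wave Strichartz estimates give $\|e^{itD}f\|_{(\mu)}\les\|f\|_2$ and
\begin{equation}\label{wstr}
 \Big\|\int_s^te^{i(t-\tau)D}F\,d\tau\Big\|_{(\mu)}\les\min\big(\|F\|_{L^1L^2},\ \mu^{5/12}\|F\|_{L^{4/3}L^{3/2}}\big).
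\end{equation}
By H\"older's inequality and (D) with $r=9/5$,
\begin{equation}\label{bil}
 \|\dot P_\mu(w\overline{w'})\|_{L^{4/3}L^{3/2}}\les\mu^{-1/6}(\|w\|_Z\|w'\|_Z)^{3/4}\|\dot P_\mu(w\overline{w'})\|_{L^\I L^1}^{1/4}.
\end{equation}
Consequently
\begin{equation}\label{tri}
 \Big|\int_J\int\dot P_\mu n\;w\overline{w'}\,dx\,dt\Big|\les\mu^{1/4}c_\mu(J)\|w\|_{Z(J)}\|w'\|_{Z(J)} .
\end{equation}

Let $s=\min I$ and $\cJ_\mu(t):=\int_s^te^{i(t-\tau)D}D\dot P_\mu\rho\,d\tau$. If $N$ were a free wave, we would have $\|c_\mu(I)\|_{\ell^4}\le C_0A$ with an absolute constant $C_0$. We assume $\|c_\mu(I)\|_{\ell^4}\le2C_0A$ and prove
\begin{equation}\label{boot}
 \sum_\mu\|\cJ_\mu\|_{(\mu)}\les\eta^{1/12}.
\end{equation}
For small $\eta_0$, a continuity argument in the right endpoint of $I$ then removes the assumption, and \eqref{free} follows.

\emph{Step 1: normal form.}
For dyadic $\la\ge1$ put $u_\la:=P_\la u$ and
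\[
 a_\la:=\|u_\la\|_{L^2L^4},\qquad b_\la:=\sum_{\nu\ge1}\min(\nu/\la,1)\,a_\nu .
\]
For $\la<1$ we set $u_{\le\la}:=0$ and $b_\la:=0$. Splitting $u=u_{\le\la}+u_{>\la}$, and using Bernstein's inequality and the equation, we get for $\la\ge1$
\begin{equation}\label{bb}
\begin{gathered}
 \|u\|_{L^2L^4}+\|u_{\le\la}\|_{L^2L^\I}+\|\dot P_{\le\la}(nu)\|_{L^2L^2}\les\la b_\la,\\
 \|u_{>\la}\|_{L^2L^4}\le b_\la,\qquad\|\p_tu_{\le\la}\|_{L^2L^4}\les\la^2b_\la .
\end{gathered}
\end{equation}
For dyadic $\La\ge2^5$ put $\Om^\La_\la:=(-\De)^{-1}P_\la(n\,u_{\le\la/\La})$ and $u^\La_\la:=u_\la-\Om_\la^\La$. Then
\begin{equation}\label{nf}
 (i\p_t-\De)u^\La_\la=P_\la(n\,u_{>\la/\La})-i\p_t\Om_\la^\La .
\end{equation}
Only frequencies $\sim\la$ of $n$ enter $\Om_\la^\La$, and $\|\dot P_\mu\dot n\|_2\les\mu$. So \eqref{bb} gives
\begin{equation}\label{Om}
 \|\Om^\La_\la\|_{L^2L^4}+\|\p_t\Om_\la^\La\|_{L^2L^{4/3}}\les\La^{-1}b_{\la/\La}.
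\end{equation}
Also $\|\Om_\la^\La\|_2\les\la^{-1}\|n\|_2\|u\|_4\les\eta/\la$. Hence $\|u_\la^\La\|_{L^\I L^2}\les\eta_\la$, where $\eta_1:=1$ and $\eta_\la:=\eta/\la$ for $\la\ge2$.

\emph{Step 2: Strichartz bounds for $u$.}
Let $\la_0\ge1$ be dyadic and $\omega_\la:=\min(\la^{1/2},\la_0^{-1/4}\la^{3/4})$. For a sequence $(x_\la)$ write $\|x_\la\|_\omega^2:=\sum_\la\omega_\la^2x_\la^2$, and put $\cX:=\|a_\la\|_\omega$. For $\nu\le\la$ we have $(\la/\nu)^{1/2}\le\omega_\la/\omega_\nu\le(\la/\nu)^{3/4}$. So Schur's test gives
\begin{equation}\label{schur}
 \|b_\la\|_\omega\les\cX,\qquad\|\La^{-1}b_{\la/\La}\|_\omega+\Big\|\sum_{\nu>\La\la}a_\nu\Big\|_\omega\les\La^{-1/4}\cX .
\end{equation}
Write $\nu\approx\la$ for $\la/\La<\nu\le\La\la$, and decompose these $u_\nu$ with the larger parameter $\La^4$. Then \eqref{nf} becomes
\begin{gather*}
 (i\p_t-\De)u_\la^\La=\sum_{\nu\approx\la}P_\la(n\,u_\nu^{\La^4})+F_\la,\\
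 F_\la:=\sum_{\nu\approx\la}P_\la(n\,\Om_\nu^{\La^4})+P_\la(n\,u_{>\La\la})-i\p_t\Om^\La_\la .
\end{gather*}
Put $f_\la:=\|F_\la\|_{L^2L^{4/3}}$ and $g_\la:=\|(i\p_t-\De)u_\la^{\La^4}\|_{L^2L^{4/3}}$. By \eqref{nf}, \eqref{Om} and \eqref{schur},
\[
 \|f_\la\|_\omega\les(\La^{3/4}\La^{-1}+\La^{-1/4})\cX,\qquad\|g_\la\|_\omega\les_\La\cX .
\]

Let $0<\delta<1$. By H\"older's inequality,
\[
 \Big(\sum_{\mu\le8\La\la}\mu^{1/4}c_\mu(J)\Big)^4\les(\La\la)^{1/2}\sum_{\mu\le8\La\la}\mu^{1/2}c_\mu(J)^4 ,
\]
and the right side is additive in $J$. So for each $\la$ we can divide $I$ into $L_\la$ intervals $J$ on which it is at most $\delta^4$, with
\[
 L_\la\le1+\delta^{-4}(\La\la)^{1/2}\sum_{\mu\le8\La\la}\mu^{1/2}c_\mu(I)^4,\qquad\text{hence}\qquad\sum_{\la\ge1}L_\la/\la\les_{\La,\delta}1 .
\]
On such an interval we estimate the Duhamel integral of $P_\la(nu_\nu^{\La^4})$ in $L^2L^4$ by duality. This leads to a pairing with $P_\la w$, where $\|w\|_{Z(J)}\les1$. Only the frequencies $\mu\le8\La\la$ of $n$ contribute, so \eqref{tri} gives
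\[
 \|u_\la^\La\|_{L^2(J;L^4)}\les\eta_\la+\|F_\la\|_{L^2(J;L^{4/3})}+\delta\sum_{\nu\approx\la}\|u_\nu^{\La^4}\|_{Z(J)} .
\]
Taking the square sum over $J$ and using \eqref{Om}, we obtain
\[
 a_\la\les\La^{-1}b_{\la/\La}+f_\la+\delta\sum_{\nu\approx\la}g_\nu+L_\la^{1/2}\sum_{\nu\approx\la}\eta_\nu .
\]
Therefore $\cX\le(C\La^{-1/4}+C_\La\delta)\cX+C_{\La,\delta}(\la_0^{-1/4}+\eta)$. We fix $\La$ large and then $\delta$ small, independently of $\la_0$, and get $\cX\les\la_0^{-1/4}+\eta$. The choice $\la_0=1$ gives the first of the following bounds, and \eqref{schur} gives the second:
\begin{equation}\label{Sbd}
 \|u\|_{L^2L^4}+\|u\|_Z\les1,\qquad\sum_{\la\ge\la_0}\la b_\la^2\les\la_0^{-1/2}+\eta^2 .
\end{equation}

\emph{Step 3: the wave component.}
Take $\la_0\sim\eta^{-1/6}$. We have $\|\dot P_\mu\rho\|_1\les\mu^{-1}\|\na\rho\|_1\les\eta/\mu$. So \eqref{wstr}, \eqref{bil} and \eqref{Sbd} give $\|\cJ_\mu\|_{(\mu)}\les\mu\eta^{1/4}$. We use this for $\mu\le\la_0$.

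For $\mu>\la_0$, let $u':=u_{\le\mu/16}$ and $\tilde P:=\sum_{\mu/4\le\la\le4\mu}P_\la$. Then
\[
 \dot P_\mu\rho=\dot P_\mu\big(|u-u'|^2+2\re(\tilde Pu\,\overline{u'})\big).
\]
With $\Theta:=(\De^{-1}\tilde Pu)\overline{u'}$, the equation for $u$ gives
\[
 \tilde Pu\,\overline{u'}=i\p_t\Theta-i(\De^{-1}\tilde Pu)\p_t\overline{u'}-(\De^{-1}\tilde P(nu))\overline{u'} .
\]
By \eqref{bb}, the last two terms, as well as $|u-u'|^2$ and $\mu\Theta$, are $O(b_\mu^2)$ in $L^1L^2$. In the term $\p_t\Theta$ we integrate by parts in time. The boundary terms are bounded by
\[
 \mu\|\dot P_\mu\Theta\|_{(\mu)}\les\mu^{-1}\|u\|_{L^\I L^4}^2+\mu^{-3/4}\|u\|_{L^8L^4}^2\les\mu^{-3/4}\eta .
\]
Thus $\|\cJ_\mu\|_{(\mu)}\les\mu b_\mu^2+\mu^{-3/4}\eta$. Summing over $\mu$, the left side of \eqref{boot} is $O(\la_0\eta^{1/4}+\la_0^{-1/2}+\eta)$. This proves \eqref{boot}.

\emph{Step 4: low frequencies.}
Now let $s,t\in I$ be arbitrary. Let $\Pi$ be the orthogonal projection onto $|\xi|\le\mu_0\le1$, and let $\fy=\Pi\fy$ solve $(i\p_t-\De)\fy=0$ with $\|\fy\|_2=1$. Then
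\[
 (u|\fy)(t)-(u|\fy)(s)=-i\sum_\mu\int_s^t\int\dot P_\mu n\;u\bar\fy\,dx\,d\tau .
\]
By \eqref{tri}, the terms with $\mu\le\mu_0^{1/2}$ sum to $O(\mu_0^{1/8})$. We have $\|u\bar\fy\|_{L^1L^4}\les\|\fy\|_{L^2L^\I}\les\mu_0$. Interpolating with (D) for $r=9/5$ gives $\|\dot P_\mu(u\bar\fy)\|_{L^1L^2}\les(\mu_0/\mu)^{2/11}$. So the other terms sum to $O(\mu_0^{1/11})$.

It follows that $\|\Pi u(t)\|_2$ and $\|\Pi u(s)\|_2$ differ by $O(\mu_0^{1/11})$. Take $\mu_0=\|u(t)\|_{\dot H^{1/2}}$. By conservation of mass,
\[
 \|(1-\Pi)u(s)\|_2^2\le\|(1-\Pi)u(t)\|_2^2+C\mu_0^{1/11}\les\mu_0^{1/11}.
\]
Since $\|u\|_{\dot H^{1/2}}^2\les\mu_0\|u\|_2^2+\|(1-\Pi)u\|_2\|\na u\|_2$, we obtain \eqref{low}.
\end{proof}

\section{Solutions near the ground states}

Let $\cM:=\{W_{\s,y}^2:\s>0,\ y\in\R^4\}\subset L^2$. If $\kappa:=\dist(N,\cM)$ is small, then $N$ has a unique nearest point $W_{\s,y}^2$ in $\cM$. The parameters $(\s,y)$ depend smoothly on $n$. We write
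\[
 n=W_{\s,y}^2+r,\qquad u=zW_{\s,y}+\zeta,\qquad z\in\C,\qquad(\na\zeta|\na W_{\s,y})=0 .
\]
Here $r$ is orthogonal to the derivatives of $W^2_{\s,y}$ with respect to $\s$ and $y$. Put
\[
 b:=1-|z|^2,\qquad e:=\|\na\zeta\|_2+\|r\|_2+\|v\|_2 .
\]

\begin{lem}\label{comp}
Let $u_k$ be bounded in $H^1$, $\limsup\|N_k\|_2\le S$ and $\limsup h(u_k,N_k)\le0$. Then $\|u_k\|_{\dot H^{1/2}}\to0$. If also $\liminf\|\na u_k\|_2>0$, then $\dist(N_k,\cM)\to0$ and $\s_k\to0$.
\end{lem}
\begin{proof}
If $\|\na u_k\|_2\to0$, we interpolate. So assume $\liminf\|\na u_k\|_2>0$. Then
\[
 \|\na u_k\|_2^2\le\int n_k|u_k|^2dx+o(1)\le S\|u_k\|_4^2+o(1).
\]
By the compactness of extremizing sequences \cite{Lions}, $u_k=z_kW_{\s_k',y_k'}+o(1)$ in $\dot H^1$, with $|z_k|\sim1$. It follows that $(n_k|W^2_{\s_k',y'_k})\to S^2$. Hence $N_k-W^2_{\s_k',y_k'}\to0$ in $L^2$, and $\s_k/\s_k'\to1$.

The function $z_k^{-1}\s_k'u_k(y_k'+\s_k'x)$ tends to $W\notin L^2$ in $L^4$, and its $L^2$ norm is $O(1/\s_k')$. So $\s_k'\to0$ by Fatou's lemma. Hence the part of $u_k$ above any fixed frequency tends to zero in $L^2$, which gives $\|u_k\|_{\dot H^{1/2}}\to0$.
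\end{proof}

\begin{lem}\label{near}
There are absolute constants $\kappa_0,L_0>0$ with the following property. Let $u\in H^1\setminus\{0\}$ and $N\in L^2$ satisfy
\begin{equation}\label{hyp}
 \kappa\le\kappa_0,\qquad\|\na u\|_2^2\le S^2+\kappa_0,\qquad E_Z(u,N)\le S^2/2+(S-\|N\|_2)_+^3 .
\end{equation}
Then
\[
 0<e\les\min(\sqrt\kappa,|b|),\qquad\|j\|_1\le e\|u\|_2 .
\]
Moreover $\dot\cV_R/b\sim1$ for all $R\ge L_0(\s+|y|)$ and $0<\vartheta\le1$. Finally, $b>0$ if $\|N\|_2<S$, and $b<0$ if $\|\na u\|_2>S$.
\end{lem}
\begin{proof}
Write $W$ for $W_{\s,y}$. The eigenvalues of $-\De f=\mu W^2f$ in $\dot H^1$ are $1,3,6,\dots$. The first eigenspace is spanned by $W$, and the second by the derivatives of $W$ with respect to $\s$ and $y$; see \cite{BE}. Write $\zeta=\zeta'+\zeta''$, where $\zeta'$ is the projection onto the second eigenspace. Then $(r|W\zeta')=0$, $\|W\zeta''\|_2^2\le\frac16\|\na\zeta''\|_2^2$, and
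\[
 \cQ:=\int|\na u|^2-W^2\rho\,dx=\int|\na\zeta|^2-W^2|\zeta|^2dx\ge\tfrac23\|\na\zeta'\|_2^2+\tfrac56\|\na\zeta''\|_2^2 .
\]
By \eqref{hyp}, $\cQ=h+\int r\rho\,dx\les\kappa$, so $e\les\sqrt\kappa$. Also $e>0$, since $W\notin L^2$. By Sobolev's inequality,
\[
 \int|j|^2/\rho\,dx=\|\na u\|_2^2-\|\na|u|\|_2^2\le\cQ\le e^2 ,
\]
which gives the bound on $\|j\|_1$.

Define $\beta=O(e)$ by $(r|W^2)=-\beta S^2$. Expanding the energy,
\[
 E_Z-\tfrac12S^2=\cQ-2\big(r\big|W\re(\bar z\zeta'')\big)+\tfrac12\|r\|_2^2+\tfrac12\|v\|_2^2-b\beta S^2+O(e^3).
\]
The second term on the right is at most $\frac13\|r\|_2^2+\frac12|z|^2\|\na\zeta''\|_2^2$ in absolute value, and $|z|^2\le4/3$. The left side is at most $e^3$. Hence $e^2\les b\beta$. Thus $b$ and $\beta$ are nonzero and have the same sign, and $e\les|b|$.

If $\|N\|_2<S$, then $2\beta S^2>\|r\|_2^2+\|v\|_2^2$, so $b>0$. If $\|\na u\|_2>S$, then $bS^2<\|\na\zeta\|_2^2\les\sqrt\kappa\,|b|$, so $b<0$.

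Since $(W^3|\zeta)=0$, we have $h=\beta S^2+O(e|b|)$ and $(n|n-\rho)=(b-\beta)S^2+O(e|b|)$. Therefore
\[
 K=\tfrac12S^2(b+3\beta)+O(e|b|),\qquad\text{and so}\qquad K/b\sim1 .
\]
By \eqref{Vdot}, the difference $\dot\cV_R-K$ is an integral over $|x|>R$. Its integrand consists of the term $n\rho$ and of quadratic terms in $\na u$, $u/|x|$, $n$, $v$, $\phi/|x|$, with uniformly bounded coefficients. It vanishes at the static solutions $(e^{i\theta}W,W^2)$. Let $\tau$ be the norm of $|\na W|+W/|x|+W^2$ in $L^2(|x|>R)$. At $(zW,W^2)$ the difference is affine in $|z|^2$, hence $O(\tau^2|b|)$. Adding $(\zeta,r,v)$ changes it by $O(\tau e+e^2)$. So it is much smaller than $|b|$ if $L_0$ is large and $\kappa_0$ is small.
\end{proof}

\begin{prop}\label{pass}
For each $M>0$ there is $\kappa_1\in(0,\kappa_0]$ with the following property. Let $(u,N)$ be a solution on a compact interval $J$ with $0<\|u\|_2\le M$. Suppose that \eqref{hyp}, $\kappa\le\kappa_1$ and $\|N\|_2<S$ hold on $J$. Then for all $s,t\in J$,
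\[
 \|u(s)\|_{\dot H^{1/2}}^4\les_M\|u(t)\|_{\dot H^{1/2}}+\s(t).
\]
\end{prop}
\begin{proof}
Differentiating the orthogonality conditions on $r$ and using $\dot n=-\na\cdot v$, we get $|\dot\s|+|\dot y|\les\|v\|_2\les b$. Let $t_1=\min J$ and $\s_1=\s(t_1)$, and translate so that $y(t_1)=0$. Take $R=2L_0\s_1$ and $\vartheta=1$. As long as $|\s-\s_1|+|y|\le\s_1/2$, Lemma \ref{near} and \eqref{Vbd} give
\[
 |\s(t)-\s_1|+|y(t)|\les\int_{t_1}^tb\,d\tau\les\sup_{[t_1,t]}|\cV_R|\les_M\s_1\sqrt{\kappa_1}.
\]
For small $\kappa_1$ this holds on all of $J$, by continuity. Thus $\int_Jb\,d\tau\les\s(t)$ for every $t\in J$.

Let $P:=1-\dot P_{\le\mu}$. Then $\frac d{dt}\|Pu\|_2^2=2\im(nu|P^2u)$. The right side vanishes if $u$ is replaced by $zW_{\s,y}$, so it is $O(\|\zeta\|_4)=O(b)$, uniformly in $\mu$. With $\mu\sim\|u(t)\|_{\dot H^{1/2}}$ we obtain
\[
 \|Pu(s)\|_2^2\les\|Pu(t)\|_2^2+\s(t)\les\mu+\s(t).
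\]
The claim follows from $\|u\|_{\dot H^{1/2}}^2\les\mu\|u\|_2^2+\|Pu\|_2\|\na u\|_2$.
\end{proof}

\section{Scattering at and beyond the ground state energy}

\begin{prop}\label{apriori}
For $M>0$ and $0<B<S$ there are $B'<S$ and $\e_3>0$ such that every solution with $\|u_0\|_2\le M$, $\|N_0\|_2\le B$ and $E_Z\le S^2/2+\e_3$ satisfies $\|N(t)\|_2\le B'$ on its lifespan.
\end{prop}
\begin{proof}
Suppose not, and put $\gamma(t):=S-\|N(t)\|_2$. Then for each large $k$ there is a solution $(u_k,N_k)$ with such data and with $E_Z\le S^2/2+k^{-3}$, for which $\gamma$ reaches $1/k$ at a first time $t_k>0$. Clearly $u_k\ne0$. On $[0,t_k]$ we have $E_Z\le S^2/2+\gamma^3$. At the times where also $\gamma\le1/2$, this gives
\begin{equation}\label{hsmall}
 h\le S\gamma,\qquad\|\na u_k\|_2^2\le Sh/\gamma\le S^2 .
\end{equation}

For $0<\delta<\min(S-B,1/2)$, let $s_k=s_k(\delta)$ be the last time before $t_k$ at which $\gamma=\delta$. It suffices to find one $\delta$ such that
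\begin{equation}\label{goal}
 \liminf_{k\to\I}\|u_k(s_k)\|_{\dot H^{1/2}}=0 .
\end{equation}
Indeed, (C) then applies at time $s_k$ for infinitely many $k$. It gives $\gamma(t_k)\ge\delta/2$, which is absurd.

Let $\eta_0$ be given by Proposition \ref{small} with $A=M+S+1$.

\emph{Case 1: for some $\delta$ and infinitely many $k$, we have $\|\na u_k\|_2\le\eta_0$ on $[s_k,t_k]$.}
By \eqref{hsmall} and Lemma \ref{comp}, $\|u_k(t_k)\|_{\dot H^{1/2}}\to0$. So \eqref{low} gives \eqref{goal}.

\emph{Case 2: there is no such $\delta$.}
By a diagonal argument there are $\tau_k\le t_k$ with $\sup_{[\tau_k,t_k]}\gamma\to0$ and $\|\na u_k(\tau_k)\|_2>\eta_0$. Put $\kappa(t):=\dist(N_k(t),\cM)$. By Lemma \ref{comp},
\begin{equation}\label{tau}
 \|u_k(\tau_k)\|_{\dot H^{1/2}}\to0,\qquad\kappa(\tau_k)\to0,\qquad\s_k(\tau_k)\to0 .
\end{equation}
Let $\kappa_*>0$ be small. Choose $\eta\le\eta_0$ so that the left side of \eqref{free} is at most $\kappa_*$. By \eqref{hsmall} and Lemma \ref{comp} we can then choose $\delta$ such that, on $[s_k,t_k]$,
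\begin{equation}\label{alt}
 \kappa(t)\ge\kappa_*\quad\Longrightarrow\quad\|\na u_k(t)\|_2\le\eta .
\end{equation}
For large $k$ we have $\tau_k\in[s_k,t_k]$ and $\kappa(\tau_k)<\kappa_*$. Let $\tau_k'$ be the first time in $[s_k,\tau_k]$ at which $\kappa\le\kappa_*$.

We claim that $\kappa\les\kappa_*$ on $[\tau_k',\tau_k]$. Let $(t',t'')$ be a component of $\{\kappa>\kappa_*\}$ in this interval, so that $\kappa(t')=\kappa(t'')=\kappa_*$. Let $(\s,y)$ be the parameters at time $t'$. By \eqref{alt} and \eqref{free},
\[
 \|N_k(t)-e^{i(t-t')D}W^2_{\s,y}\|_2\le2\kappa_*\qquad(t'\le t\le t'').
\]
Thus $|\kappa(t)-f((t-t')/\s)|\le2\kappa_*$, where $f(s):=\dist(e^{isD}W^2,\cM)$. We have $f(s)\les|s|$. Since $\cM$ consists of real functions, also
\[
 f(s)\ge\|\sin(sD)W^2\|_2\gtrsim\min(|s|,1).
\]
The lower bound at $t=t''$ gives $(t''-t')/\s\les\kappa_*$. The upper bound then gives the claim.

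If $\kappa_*$ was chosen small enough, Proposition \ref{pass} therefore applies on $[\tau_k',\tau_k]$. With \eqref{tau} it yields $\|u_k(\tau_k')\|_{\dot H^{1/2}}\to0$. If $s_k<\tau_k'$, then $\|\na u_k\|_2\le\eta$ on $[s_k,\tau_k']$ by \eqref{alt}. So \eqref{low} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $B'$ and $\e_3$ from Proposition \ref{apriori}, and $\e_2$ from Proposition \ref{crit} with $B'$ in place of $B$. Then $\e=\min(\e_2,\e_3)$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $u_0=0$, then $\|N_0\|_2\le S$ and $N$ is a free wave. Otherwise $\|N_0\|_2\ne S$ by Lemma \ref{outer}. If $\|N_0\|_2<S$, Theorem \ref{thm1} applies. If $\|N_0\|_2>S$, then $\int n\rho\,dx>S^2$ at all times. This excludes scattering, which would imply that $N$ is bounded in $L^2$ and $\|u(t)\|_4\to0$.
\end{proof}

\section{Finite time blow-up for radial data}

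\begin{proof}[Proof of Theorem \ref{thm2}(2)]
Suppose that $T_+=\I$. Constants may depend on $\|u_0\|_2$. Put $\cE:=\|\na u\|_2^2+\|N\|_2^2$ and $\cD:=\cE-2S^2$. By Lemma \ref{outer}, both $\|\na u\|_2$ and $\|N\|_2$ exceed $S$. So $\cD>0$ and $K\le-\cD/2$.

The radial Sobolev inequality gives $\|u\|^2_{L^\I(|x|>R)}\les R^{-3}\|u\|_2\|\na u\|_2$. Hence
\[
 \int_{|x|>R}|n|\rho\,dx\les R^{-3/2}\|n\|_2\|\na u\|_2^{1/2}\les\vartheta\cE+C_\vartheta R^{-6}.
\]
The quadratic part of $q_Z$ is nonnegative. So \eqref{Vdot} and Hardy's inequality give, for all $R>0$,
\begin{equation}\label{radvir}
 \dot\cV_R\le-\cD/2+C\vartheta\cE+C_\vartheta R^{-6}.
\end{equation}

\emph{Step 1: a fixed radius.}
By Lemma \ref{comp} there is $\delta>0$ such that \eqref{hyp} and $\s\le1$ hold whenever $\cD\le\delta$. Then $y=0$ by symmetry. At such times Lemma \ref{near} gives, for all $R\ge L_0$ and all $\vartheta$,
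\begin{equation}\label{mono}
 -\dot\cV_R\gtrsim\cD+\|j\|_1+\|n\|_2\|v\|_2 ,
\end{equation}
since the right side is $O(|b|)$. Fix $\vartheta$ so that $C\vartheta\cE\le\cD/8$ whenever $\cD\ge\delta$. Then fix $R_0\ge L_0$ with $C_\vartheta R_0^{-6}\le\delta/8$. By \eqref{radvir}, the bound \eqref{mono} with $R=R_0$ also holds when $\cD\ge\delta$. So it holds at all times.

Suppose that $\cV_{R_0}\ge0$ for all $t\ge0$. Then $\int_0^\I(\cD+\|j\|_1)\,dt<\I$. By \eqref{mass}, some fixed ball contains half of the mass for all $t\ge0$. But $\cD(t_k)\to0$ along a sequence, so $\|u(t_k)\|_{\dot H^{1/2}}\to0$ by Lemma \ref{comp}. This is a contradiction. Hence $\cV_{R_0}$ becomes negative. Since $-\dot\cV_{R_0}\gtrsim|\cV_{R_0}|$ by \eqref{mono} and \eqref{Vbd}, it tends to $-\I$.

\emph{Step 2: a shrinking radius.}
By \eqref{radvir} and \eqref{Vbd} there are $C_1,C_2$ such that, for $0<R\le R_0$,
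\[
 \dot\cV_R\le-\tfrac38\cE+C_2R^{-6},\qquad|\cV_R|\le C_1R\cE,\qquad|\p_R\cV_R|\le C_1\cE .
\]
Choose $t_0$ with $-R_0^5\cV_{R_0}(t_0)>8C_1C_2$, and put
\[
 R(t):=R_0-\frac{t-t_0}{48C_1},\qquad F(t):=-R(t)^5\,\cV_{R(t)}(t).
\]
As long as $R(t)>0$,
\[
 F'\ge\Big(\frac38-\frac1{48}-\frac5{48}\Big)R^5\cE-\frac{C_2}R\ge\frac1R\Big(\frac F{8C_1}-C_2\Big).
\]
So $F$ is increasing, and $\cE(t)\ge F(t_0)/(C_1R(t)^6)$. This tends to infinity as $t\uparrow t_0+48C_1R_0$, which contradicts $T_+=\I$.
\end{proof}

\section{Grow-up without symmetry}

In this section we prove Theorem \ref{thm2}(1). Suppose that $(u,N)$ exists on $[0,\I)$ and is bounded in $H^1\times L^2$. Constants may depend on this solution.

\subsection{Concentrations move with bounded speed}
Let $\tilde P_\mu$ be a fattened version of $\dot P_\mu$. The paraproduct decomposition gives
\[
 \sum_\mu\mu^{2/3}\|\tilde P_\mu|f|^2\|_{3/2}\les\|\na f\|_2^2 ;
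\]
one uses $L^2\times L^6$ for the high-low products and $L^3\times L^3$ for the high-high products. We also have $\|g\|_3\le\|g\|_2^{2/3}\|g\|_\I^{1/3}$. So there is $\e_0>0$ with the following property. If $\|g\|_2\le\sup_t\|N(t)\|_2$, and if $|\dot P_\mu g|\le\e_0\mu^2$ on a set $O$ for all $\mu$, then
\begin{equation}\label{nobub}
 \sum_\mu\int_O|\dot P_\mu g|\,\big|\tilde P_\mu|f|^2\big|\,dx\le\tfrac12\|\na f\|_2^2 .
\end{equation}

Call $(t,x,\la)\in[0,\I)\times\R^4\times2^\Z$ a \emph{bubble} if $|\dot P_\la n(t,x)|\ge\e_0\la^2$. Since $n([0,T])$ is compact in $L^2$, the bubbles with $t\le T$ have $|x|+\la+\la^{-1}\le C(T)$. In \eqref{duh} we have
\begin{equation}\label{freedec}
 \sup_\la\la^{-2}\|\dot P_\la e^{itD}N_0\|_\I\to0\qquad(t\to\I),
\end{equation}
and $\dot P_\la$ of the integral is $O(\la^4)$ in $L^\I$ by \eqref{disp}. So all bubbles have $\la\gtrsim1$. Finally $\|\dot P_\la\dot n\|_\I\les\la^3$, so for each bubble
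\begin{equation}\label{persist}
 \|n(s)\|_{L^2(B_{C/\la}(x))}\gtrsim1\qquad(s\ge0,\ |s-t|\le1/(C\la)).
\end{equation}

\begin{lem}\label{chain}
There is $L\ge1$ such that every bubble $(t,x,\la)$ has one of the following properties.
\begin{enumerate}
\item $t\le L$.
\item $\int_{B_L(x)}\rho(s)\ge1/L$ for some $s\in[t-L,t]$.
\item There is a bubble $(t',x',\la')$ with $1/L\le\la(t-t')\le L$ and $\la|x-x'|\le L$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that the bubbles $(t_k,x_k,\la_k)$ have none of these properties for $L=k$. Put
\[
 (u_k,n_k)(t,x):=(\la_k^{-1}u,\la_k^{-2}n)(t_k+t/\la_k,x_k+x/\la_k).
\]
These functions are bounded in $L^\I_t(\dot H^1\times L^2)$. We claim that, along a subsequence,
\begin{equation}\label{vanish}
 u_k\to0\quad\text{in }L^2_{loc}((-\I,0]\times\R^4).
\end{equation}
If $\la_k$ is bounded, this follows from the failure of (2).

Let $\la_k\to\I$. Since $\p_tn_k$ is bounded in $\dot H^{-1}$, we may assume that $n_k(t)\to n_\I(t)$ weakly in $L^2$, locally uniformly in $t$. Fix $t<0$. By the failure of (3), the bound \eqref{nobub} holds for $g=n_\I(t)$ and $O=\R^4$. So $H:=-\De-n_\I(t)$ satisfies $-\frac12\De\le H\le-\frac32\De$ in the sense of forms. In particular it has no eigenvalue in $(-\I,0]$. By Ionescu and Jerison \cite{IJ}, a Schr\"odinger operator with a real potential in $L^2(\R^4)$ has no positive eigenvalue either.

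The operator $1_{B_R}H^{-1/2}$ is compact on $L^2$. So the RAGE theorem \cite[Theorem 5.8]{CFKS} gives
\begin{equation}\label{rage}
 \sup_{\|\na f\|_2\le1}\frac1T\int_0^T\|e^{isH}f\|_{L^2(B_R)}^2\,ds\to0\qquad(T\to\I).
\end{equation}
The functions $U_k(s):=u_k(t+s/\la_k)$ solve $(i\p_s-\De)U_k=n_k(t+s/\la_k)U_k$. Thus they are precompact in $C_{loc}(\R;L^2_{loc})$, and each limit has the form $e^{isH}f$ with $\|\na f\|_2\les1$. By \eqref{rage}, the bounded function
\[
 \omega_T(t):=\limsup_{k\to\I}\frac1T\int_0^T\|u_k(t+s/\la_k)\|^2_{L^2(B_R)}\,ds
\]
tends to zero as $T\to\I$, for each $t<0$. By the theorems of Fubini and Fatou,
\[
 \limsup_{k\to\I}\int_{-R}^0\|u_k(t)\|_{L^2(B_R)}^2\,dt\le\int_{-R}^0\omega_T(t)\,dt .
\]
Letting $T\to\I$ proves \eqref{vanish}.

Now evaluate $\la_k^{-2}\dot P_{\la_k}N(t_k,x_k)$ by \eqref{duh}. The free part tends to zero by \eqref{freedec}. For fixed $T$, so does the integral over $s\ge t_k-T/\la_k$, by \eqref{vanish} and the bound on $|u_k|^2$ in $L^2_x$. In the rest of the integral we insert the momentum law \eqref{laws} in the form
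\[
 \rho=2\De^{-2}\na\cdot(\p_tp+\na\cdot\Sigma),
\]
and integrate by parts in time. Since $p$ and $\Sigma$ are bounded in $L^1_x$, \eqref{disp} shows that this part is $O(T^{-1/2})$, uniformly in $k$. For large $T$ this contradicts the definition of a bubble.
\end{proof}

Starting from any bubble, we apply (3) repeatedly until (1) or (2) holds. This happens after finitely many steps, because $\la$ is bounded on compact time intervals. The resulting chain moves backward in time with speed at most $L^2$, in steps of duration $O(1)$. By \eqref{mass}, the mass in $\{|x|\ge C(1+t)\}$ stays below $1/L$ if $C$ is large. It follows that all bubbles satisfy $|x|\les1+t$.

We now take the limits of Section \ref{ss:lim} with $t_k=0$ and $x_k=0$. Let $\cC$ be the set of limit points, along the chosen subsequence, of the points $(t,x)/k$, where $(t,x,\la)$ is a bubble with $k\le t\le2k$. This is a compact subset of $[1,2]\times\R^4$.

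We claim that $\cC\subset\cA$. Let $X\in\cC$ and let $r$ be small. Follow the chain from a bubble near $kX$ backward for the time $rk$. If it continues that long, then \eqref{persist} holds on a fixed fraction of each step. So the integral of $n^2$ over $B_{Crk}(kX)$ is $\gtrsim rk$. Otherwise (2) occurs in this ball, and \eqref{speed} gives the same lower bound for the integral of $\rho$. Hence $\m(B_{C'r}(X))\gtrsim r$, as claimed.

\subsection{The transverse virial identity}
By Lemma \ref{tangent}, the symmetric matrix $\av\Sigma$ has rank at most one almost everywhere on $\cC$. Choose a measurable field of unit vectors $\omega(X)$ such that $\av\Sigma$ vanishes on $\omega^\perp$. Put
\[
 a_\parallel:=\omega\cdot\av{\re(\na\bar u\otimes\na u)}\omega,\qquad v_\parallel:=\omega\cdot\av{v\otimes v}\omega\ge0 .
\]
Taking the trace of $\av\Sigma$ over $\omega^\perp$, and using $\av G=0$, we find
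\[
 2\av{|\na u|^2}-2a_\parallel+\av{|v|^2}-v_\parallel=\tfrac32\av{n\rho},\qquad\av{n\rho}=\av{n^2}-\av{|v|^2}.
\]
So the energy density $e_Z:=|\na u|^2-n\rho+\frac12(n^2+|v|^2)$ satisfies, almost everywhere on $\cC$,
\begin{equation}\label{trans}
 2\av{e_Z}=2a_\parallel+\tfrac12\av{n^2}+\tfrac12\av{|v|^2}+v_\parallel\ge2a_\parallel+\tfrac12\av{n^2}.
\end{equation}
We will prove that
\begin{equation}\label{two}
 \int_\cC\av{e_Z}\,d\m\le E_Z,\qquad\int_\cC\Big(2a_\parallel+\tfrac12\av{n^2}\Big)d\m\ge S^2 .
\end{equation}
With \eqref{trans} this gives $2E_Z\ge S^2$, which is the desired contradiction.

Let $\delta>0$. Choose disjoint compact sets $\cC_1,\dots,\cC_m\subset\cC$ and unit vectors $\omega_l$ such that $|\omega-\omega_l|\le\delta$ on $\cC_l$ and $\m(\cC\setminus\bigcup\cC_l)\le\delta$. Choose smooth functions $\chi_0,\dots,\chi_m$ of $(t,x)$ with $\sum\chi_l^2=1$, such that $\chi_0=0$ near $\cC$ and $\chi_l=1$ on $\cC_l$. We also require that $U:=\supp(1-\chi_0^2)$ is compact and $\m(U\setminus\cC)\le\delta$. For $t\in[k,2k]$ put $f_l:=\chi_l(t/k,x/k)\,u(t,x)$.

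For large $k$, the support of $f_0$ is at distance $\gtrsim k$ from all bubbles at time $t$. We apply \eqref{nobub} on a neighborhood $O$ of this support which has width $\sim k$ and contains no bubble. Outside $O$, the function $\tilde P_\mu|f_0|^2$ is $O(\min(\mu^2,(\mu k)^{-1}))$ in $L^2$. Summing over $\mu$, we get
\begin{equation}\label{f0}
 \int|\na f_0|^2-n|f_0|^2\,dx\ge-o(1),
\end{equation}
uniformly in $t\in[k,2k]$. Hence $\int(1-\chi_0^2(t/k,x/k))\,e_Z\,dx\le E_Z+o(1)$. Averaging in $t$, and letting $k\to\I$ and then $\delta\to0$, gives the first part of \eqref{two}.

For the second part, define $\theta\ge0$ by $\theta^2S^2=\int_{(t,x)\in kU}n^2\,dx$, and put
\[
 A_\parallel:=\sum_{l\ge1}\|\omega_l\cdot\na f_l\|_2^2,\qquad A:=\sum_{l\ge1}\|\na f_l\|_2^2,\qquad I:=\sum_{l\ge1}\int n|f_l|^2dx .
\]
We have $\sum_{l\ge0}\|\na f_l\|_2^2=\|\na u\|_2^2+O(k^{-2})$. By \eqref{f0}, $A-I\le E_Z-\frac12\|N\|_2^2+o(1)$. Since $E_Z<S^2/2$, it follows for large $k$ that
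\begin{equation}\label{gap}
 I-A\ge\tfrac12(\|N\|_2^2-S^2)>0 .
\end{equation}
Here we used Lemma \ref{outer}. As $I\le\theta A$, we must have $\theta>1$.

A linear change of variables with determinant one turns Sobolev's inequality into
\[
 S\|f\|_4^2\le\theta^3\|\omega_l\cdot\na f\|_2^2+\theta^{-1}\big(\|\na f\|_2^2-\|\omega_l\cdot\na f\|_2^2\big).
\]
Therefore $I-A\le(\theta^4-1)A_\parallel$. On the other hand, \eqref{gap} gives $I-A\ge\frac12S^2(\theta^2-1)$. Thus $2A_\parallel\ge S^2/(\theta^2+1)$, and
\[
 2A_\parallel+\tfrac12\theta^2S^2\ge S^2\Big(\frac1{\theta^2+1}+\frac{\theta^2}2\Big)\ge S^2 .
\]
Averaging over $t\in[k,2k]$, and letting $k\to\I$ and then $\delta\to0$, gives the second part of \eqref{two}. This proves Theorem \ref{thm2}(1). \qed

\end{document}
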